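\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\alg}[1]{\mathbf{#1}}
\newcommand{\ints}{\mathbb Z}
\newcommand{\complex}{\mathbb C}
\newcommand{\Weil}{\mathcal W}
\newcommand{\ff}{\mathbf f}
\newcommand{\Fs}{F^{s}}
\newcommand{\Fu}{F^{ur}}
\newcommand{\nn}{\underline n}
\newcommand{\LG}{{}^L\tilde G}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Cent}{Cent}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Fr}{Fr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Metaplectic Tori and Supercuspidal L-Packets}
\author{Claude}
\date{Autonomous unpublished manuscript}

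\begin{abstract}
We attach a Langlands parameter of a Brylinski--Deligne cover to each irreducible genuine representation of each of its maximal tori, given $\chi$-data. For tame covers of tamely ramified quasi-split groups, in odd residue characteristic prime to the order of the Weyl group, we use this to construct an L-packet for every supercuspidal parameter, of any depth. The packets are disjoint, and we determine exactly which of them are empty.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Let $\alg G$ be a quasi-split connected reductive group over a nonarchimedean local field $F$ containing $n$ distinct $n^{th}$ roots of unity. A central extension of $\alg G$ by $\alg K_2$, in the sense of Brylinski and Deligne \cite{BD}, gives a cover of $G=\alg G(F)$:
$$1\to\mu_n\to\tilde G\to G\to1 .$$
The basic local problem is to arrange the irreducible genuine representations of $\tilde G$ into finite packets indexed by Langlands parameters.

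Weissman took up the case of a torus $\alg S$ in \cite{W1}. An irreducible genuine representation of $\tilde S$ determines a genuine character of the cover of an isogenous torus $\alg S^\#$, and the representations sharing this character form a torsor for the dual of a finite \emph{packet group} $P^\dag(\tilde S)$. To turn the character into a parameter one needs a base-point, and \cite{W1} singles out that choice as a difficulty. Covers of tori have since been studied further in \cite{W2,Nak,SZ}, and L-groups of covers have been constructed by Weissman \cite{W3} and Zhao \cite{Zh}; see also \cite{GG}.

Tori matter because representations of $\tilde G$ are built from them, and the elliptic tori should account for the supercuspidal L-packets. For linear groups this was carried out by DeBacker and Reeder \cite{DR} in depth zero, and by Kaletha \cite{K1,K2} in all depths. For tame covers, Howard and Weissman \cite{HW} studied the representations of depth zero, and Le and Zhao \cite{LZ} have recently constructed supercuspidal L-packets of depth zero. In this paper we treat all supercuspidal parameters. There is no condition on the depth, the tori may be ramified, and no regularity is assumed.

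\subsection{Main Results}

The cover determines a quasi-split group $\alg H$, whose dual group $\hat H$ is the dual group of $\tilde G$. An explicit model of the L-group $\LG$ is given in Section \ref{LGs}. If $\alg S\subset\alg G$ is a maximal torus, then $\alg S^\#$ contains the center $\alg Z^\#$ of $\alg H$. Let $\alg M$ be the kernel of $\alg S^\#\to\alg S$, and let $\alg M_Z=\alg M\cap\alg Z^\#$. The latter group does not depend on $\alg S$. Each parameter $\phi$ has a central character $\zeta_\phi$, which is a genuine character of $\tilde Z^\#$.

Our first result, Theorem \ref{EMB}, settles the base-point problem for maximal tori of $\tilde G$. It applies to wild covers and wild tori as well as to tame ones.

\begin{thm}
Suppose that the characteristic of $F$ is not $2$. Let $\alg S$ be any maximal torus of $\alg G$, and let $\chi$ be $\chi$-data for its roots. To every genuine character $\theta$ of $\tilde S^\#$ there is canonically attached an equivalence class of parameters $\phi(\alg S,\theta,\chi)\colon\Weil_F\to\LG$. Its central character is the restriction of $\theta$.
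\end{thm}

A parameter $\phi\colon\Weil_F\to\LG$ is \emph{supercuspidal} if $S_\phi=\Cent(\phi,\hat H)$ is finite modulo $Z(\hat H)^\Gamma$. These are the discrete parameters that are trivial on $SL_2$. The following combines Theorems \ref{REP}, \ref{NS} and \ref{MAIN}.

\begin{thm}
Suppose that $\alg G$ splits over a tamely ramified extension, and that the residue characteristic does not divide $2n|W|$, where $W$ is the Weyl group. To every supercuspidal parameter $\phi$ there is attached a finite set $\Pi_\phi$ of irreducible genuine supercuspidal representations of $\tilde G$, with the following properties.
\begin{enumerate}
\item The parameter determines a torus $\alg S$, a finite set $J$ of conjugacy classes of embeddings $j\colon\alg S\to\alg G$, and a genuine character $\theta_j$ of each resulting cover $\tilde S_j^\#$. The members of $\Pi_\phi$ are the constituents of explicit compactly induced representations $\pi(j\alg S,\tau)$, where $\tau$ runs over the irreducible representations of $\tilde S_j$ lying over $\theta_j$.
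\item Inequivalent parameters have disjoint packets.
\item $\tilde Z^\#$ acts on every member of $\Pi_\phi$ by $\zeta_\phi$.
\item $\Pi_\phi$ is nonempty if and only if $\zeta_\phi$ is trivial on $M_Z$. If $\alg G$ is simply connected, then no packet is empty.
\item If $S_\phi$ lies in the dual torus of $\alg S^\#$, then
$$|\Pi_\phi|=\frac{|J|\cdot|P^\dag(\tilde S)|}{[M:M_Z]} .$$
\end{enumerate}
\end{thm}

The last formula has consequences with no linear counterpart. For the double cover of $E_8$ there are parameters with $S_\phi\cong(\ints/2\ints)^8$ whose packet has a single member (Section \ref{EX}).

Three points require new arguments. The first is the base-point. We find it on the maximal tori of $\alg G_{sc}\rtimes\alg T_{ad}$, by dividing a $\alg K_2$-extension by $n$, equivariantly for the normalizer of the torus. The second is that a supercuspidal parameter always leads to a cuspidal Deligne--Lusztig representation. The coroots on the two sides differ, and a quadratic character could destroy the comparison. The third is the variation of $\theta_j$ with $j$, which decides when a packet is empty.

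Several ideas are borrowed. Semidirect products of this kind are used by Brylinski and Deligne in their classification. Proposition \ref{LIN} is a form of Kaletha's description \cite{K3} of the Langlands--Shelstad embeddings \cite{LS} by double covers. The construction of representations follows Yu \cite{Yu1}, Kaletha \cite{K1,K2}, and Fintzen--Kaletha--Spice \cite{FKS}; compare also \cite{FK}. As in \cite{W1}, we compute with tame covers after an unramified base change. That packets of covers can be empty was observed by Weissman, and an obstruction of the kind appearing in (4) is studied by Shi and Zhao \cite{SZ}.

We do not treat parameters that are nontrivial on $SL_2$, and we do not prove character identities for the packets.

\section{Background}

\subsection{Fields}

Throughout, $F$ is a nonarchimedean local field of characteristic not $2$, with residue field $\ff$ of order $q$ and characteristic $p$. We write $\Fs\supset\Fu$ for a separable closure and the maximal unramified extension, $\Gamma$ for the Galois group, and $\Weil_F\supset I\supset P$ for the Weil group with its inertia and wild inertia subgroups. Algebraic groups are in boldface, and their $F$-points are in ordinary type.

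We fix an injective character of $\mu_n$, and ``genuine'' refers to it. We may assume that \emph{$n$ is even}. Indeed, if $n$ is odd, doubling both $n$ and the $\alg K_2$-extension pushes the cover out along $\mu_n\subset\mu_{2n}$, and does not change the genuine representations. An exponent $\pm$ denotes a sign that depends only on conventions for symbols. Such signs will not matter.

\subsection{Extensions of tori}

Let $\alg R$ be a torus with cocharacter lattice $\Lambda$. By \cite[\S3]{BD}, central extensions $\alg R'$ of $\alg R$ by $\alg K_2$ are equivalent to pairs $(Q,\tilde\Lambda)$. Here $Q$ is a $\Gamma$-invariant quadratic form on $\Lambda$, with bilinear form $B$, and $\tilde\Lambda$ is a $\Gamma$-equivariant central extension of $\Lambda$ by $F^{s\times}$ with commutator $(-1)^B$. The equivalence holds over any field, and respects Baer sums, pullback and base change. One obtains $\tilde\Lambda$ by pushing $\alg R'(\Fs(z))$ out along the tame symbol at $z=0$, and pulling back along $\lambda\mapsto\lambda(z)$. For $\mu\in\Lambda$, $u\in F^{s\times}$ and $\tilde\lambda$ above $\lambda$,
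\begin{equation}\label{conjt}
\Int(\mu(u))\,\tilde\lambda=u^{\pm B(\mu,\lambda)}\,\tilde\lambda .
\end{equation}
The automorphism group of $\alg R'$ is $\Hom(\alg R,\alg K_2)=\Hom(\Lambda,F^{s\times})^\Gamma$.

\begin{lem}\label{transfer}
Let $E/F$ be finite and separable, let $x$ be a character of $\alg R$ over $E$, and let $a\in E^\times$. The norm from $E$ to $F$ of $\lambda\mapsto a^{\langle x,\lambda\rangle}$ corresponds to the homomorphism $r\mapsto N_{E/F}\{a,x(r)\}^{\pm1}$.
\end{lem}
\begin{proof}
The transfer defines a homomorphism of sheaves $\alg R\to\alg K_2$, and commutes with base change. Over $\Fs$ it becomes the product of the conjugates of $\{a,x(r)\}$.
\end{proof}

The lemma holds equally over $\Fu$. The Hilbert symbol of $F$ sends $N_{E/F}\{a,b\}$ to $(a,b)_{E,n}$.

\subsection{Divisions}

A \emph{division} of $\alg R'$ is an extension $\alg R''$ with an isomorphism from its $n^{th}$ Baer multiple to $\alg R'$. In terms of invariants, $Q/n$ must be integral, and one gives an extension $\tilde\Lambda''$ with commutator $(-1)^{B/n}$ together with an equivariant map $\tilde\Lambda''\to\tilde\Lambda$ over $\Lambda$ that is the $n^{th}$ power on $F^{s\times}$. The image of $\alg R''(F)$ in $\tilde R$ is a continuous homomorphic section of the cover. The genuine character trivial on this section is the \emph{character of the division}.

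\begin{lem}\label{basis}
Suppose that $Q(\Lambda)\subset n\ints$, and that $\Lambda$ has a basis with lifts $e_i\in\tilde\Lambda$ permuted by $\Gamma$. Up to unique isomorphism, there is one division equipped with lifts $e_i''$ that are permuted by $\Gamma$ and map to the $e_i$.
\end{lem}
\begin{proof}
The group $\tilde\Lambda''$ is generated by $F^{s\times}$ and the $e_i''$, subject only to the prescribed commutators.
\end{proof}

\begin{lem}\label{signdiv}
Let $\alg R=\Res_{E/F}\alg G_m$. Twist the trivial division of the trivial extension by a class in $H^1(F,\Hom(\Lambda,\pm1))=H^1(E,\pm1)$. The character of the resulting division is the quadratic character of $E^\times$ attached to this class.
\end{lem}
\begin{proof}
Write the class as $\gamma\mapsto\gamma(a)/a$ with $a\in F^{s\times}$. Then $a$ trivializes the twisted extension. After this trivialization, the division differs from the trivial one by the automorphism of Lemma \ref{transfer} for $a^n\in E^\times$. Its character is $r\mapsto(a^n,r)_{E,n}^{\pm1}$, the quadratic character of $E(a)/E$.
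\end{proof}

\subsection{Tame covers}\label{tame}

Suppose that $p\nmid n$. Then a cover splits uniquely over every closed pro-$p$ subgroup, and we use these splittings without comment. Let $R^t$ be the pushout of $\alg R'(\Fu)$ along the tame symbol. It is an extension of $\alg R(\Fu)$ by $\bar\ff^\times$. Its Frobenius-fixed subgroup is an extension of $R$ by $\ff^\times$, and $\tilde R$ is the pushout of that subgroup along $u\mapsto u^{\pm(q-1)/n}$ (\cite[12.8]{BD}). A division gives a map $R''^t\to R^t$ with kernel $\mu_n(\bar\ff)$. The section of the division is the image of the Frobenius-fixed points of $R''^t$.

\subsection{Reductive groups}

Fix a pinning of $\alg G$ over $F$, with torus $\alg T$, cocharacter lattice $Y$, roots $\Phi$ and simple roots $\Delta$. Let $\alg N$ be the normalizer of $\alg T_{sc}$ in $\alg G_{sc}$. In any pinned group, $\dot w$ denotes the Tits lift of $w\in W$. The group $\alg N(\Fs)$ is generated by $\alg T_{sc}(\Fs)$ and the $\dot s_\alpha$ for $\alpha\in\Delta$. The relations are the action on the torus, the braid relations, and $\dot s_\alpha^2=\alpha^\vee(-1)$ \cite{Tits}.

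Let $\alg G'$ be the extension of $\alg G$, and $Q$ its $W\rtimes\Gamma$-invariant form on $Y$. For a simply connected group, each invariant form comes from an extension, unique up to unique isomorphism, and the adjoint group acts on that extension \cite[\S4]{BD}. Root subgroups lift canonically \cite[\S11]{BD}. This gives the Steinberg elements $w_\alpha(u)$ and $h_\alpha(u)=w_\alpha(u)w_\alpha(1)^{-1}$, which satisfy $h_\alpha(u)h_\alpha(v)=h_\alpha(uv)\{u,v\}^{Q(\alpha^\vee)}$. Since $\tilde\lambda^{-1}w_\alpha(1)\tilde\lambda=w_\alpha(z^{-\langle\alpha,\lambda\rangle})$, we have
\begin{equation}\label{conjw}
\Int(\dot s_\alpha)\,\tilde\lambda=\tilde\lambda\cdot h_\alpha(z^{-\langle\alpha,\lambda\rangle}).
\end{equation}

\subsection{The sharp root datum}

Put $Y^\#=\{y\in Y: B(y,Y)\subset n\ints\}$, and
$$n_\alpha=\frac{n}{\gcd(n,Q(\alpha^\vee))},\qquad m_\alpha=\frac{n_\alpha Q(\alpha^\vee)}{n},\qquad\tilde\alpha=\frac{\alpha}{n_\alpha},\qquad\tilde\alpha^\vee=n_\alpha\alpha^\vee .$$
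The integers $m_\alpha$ and $n_\alpha$ are coprime, and $B(\alpha^\vee,y)/n=m_\alpha\langle\tilde\alpha,y\rangle$. Write $\nn$ for the function $\alpha\mapsto n_\alpha$. Let $\alg H$ be the pinned quasi-split group with cocharacter lattice $Y^\#$, roots $\tilde\alpha$ and coroots $\tilde\alpha^\vee$ \cite{W3}. Its torus is $\alg T^\#$, its center is $\alg Z^\#$, and its coroot and coweight lattices are $Y^\#_{sc}$ and $Y^\#_{ad}$.

The form $Q/n$ is integral on $Y^\#_{sc}$. Put $e_\alpha=h_\alpha(z^{n_\alpha})$. Since $n_\alpha Q(\alpha^\vee)$ is even, $h_\alpha(z^{kn_\alpha})=e_\alpha^k$. Lemma \ref{basis}, applied to the $e_\alpha$ with $\alpha\in\Delta$, gives a homomorphism
$$\sigma\colon T^\#_{sc}\to\tilde T^\# .$$
For split $\alg G$ it is the usual one, $\tilde\alpha^\vee(u)\mapsto h_\alpha(u^{n_\alpha})$.

For any maximal torus $\alg S$, the lattice $Y^\#$ defines an isogeny $\alg S^\#\to\alg S$ with kernel $\alg M$. The image of $\tilde S^\#$ is central in $\tilde S$ \cite[Theorem 1.3]{W2}, and $P^\dag(\tilde S)$ is the quotient of the center of $\tilde S$ by this image. The group $M$ lifts tautologically to $\tilde S^\#$. By \cite[Theorem 3.1]{W1}, a genuine character $\theta$ of $\tilde S^\#$ lies under an irreducible representation of $\tilde S$ exactly when it is trivial on $M$, and then it lies under $|P^\dag(\tilde S)|$ of them.

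\section{L-Groups and Parameters}\label{LGs}

\subsection{Parameters normalizing a torus}\label{RV}

For this subsection, the data are:
\begin{itemize}
\item a quasi-split group $\alg D$, with cocharacter lattice $V$ and roots $\tilde\alpha$ indexed by $\alpha\in\Phi$;
\item its dual torus $\hat V=\Hom(V,\complex^\times)$, with normalizer $\hat N$ in the dual group;
\item a cocycle $\omega\in Z^1(\Gamma,W)$, and the twisted action $\gamma_\omega=\omega_\gamma\gamma$.
\end{itemize}
The group $W\rtimes\Gamma$ acts on the lattice
$$\Lambda_V=\{(v,k)\in V\oplus\ints^\Phi:\ k_\alpha-k_{-\alpha}=\langle\tilde\alpha,v\rangle\text{ for all }\alpha\}.$$
Let $\alg R$ be the torus defined by $\Lambda_V$ with the twisted action. It maps onto the torus defined by $V$, and the kernel is the induced torus
$$\alg C=\prod_{\alpha\in\Phi/\pm\Gamma}\Res_{F_{\pm\alpha}/F}\alg G_m .$$
In particular the map is onto on $F$-points. Here $F_\alpha$ and $F_{\pm\alpha}$ are the fields of definition of $\alpha$ and of $\{\pm\alpha\}$. Let $\sgn_\alpha$ be the character of $F_{\pm\alpha}^\times$ attached to $F_\alpha/F_{\pm\alpha}$. For a $W\rtimes\Gamma$-invariant function $f\colon\Phi\to\ints$, put $\sgn^f=\prod\sgn_\alpha^{f(\alpha)}$, a character of $C$.

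The coordinate $k_\alpha$ gives a map $d_\alpha\colon R\to F_\alpha^\times$. Recall that $\chi$-data \cite{LS} consist of characters $\chi_\alpha$ of $F_\alpha^\times$, equivariant for $\Gamma$, with $\chi_{-\alpha}=\chi_\alpha^{-1}$, and with $\chi_\alpha$ extending $\sgn_\alpha$ when $F_\alpha\ne F_{\pm\alpha}$. The character
$$\chi^f(r)=\prod_{\alpha\in\Phi/\Gamma}\chi_\alpha(d_\alpha(r))^{f(\alpha)}$$
of $R$ restricts to $\sgn^f$ on $C$.

For $w\in W$ and $\lambda=(v,k)$, define the sign
$$\eta^f_w(\lambda)=\prod_{\alpha>0,\ w\alpha<0}(-1)^{f(\alpha)k_\alpha}.$$
We omit $f$ when $f=1$. These signs have three properties.
\begin{enumerate}
\item[(E1)] If lengths add in $w_1w_2$, then $\eta^f_{w_1w_2}(\lambda)=\eta^f_{w_1}(w_2\lambda)\,\eta^f_{w_2}(\lambda)$.
\item[(E2)] For simple $\alpha$, we have $\eta^f_{s_\alpha}(s_\alpha\lambda)\,\eta^f_{s_\alpha}(\lambda)=(-1)^{f(\alpha)\langle\tilde\alpha,v\rangle}$.
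\item[(E3)] On the lattice of $\alg C$, the signs $\eta^f_{\omega_\gamma}$ define a cocycle of $\Gamma$, which corresponds to $\sgn^f$ under Shapiro's lemma.
\end{enumerate}
The first two are immediate, and they give the cocycle condition in the third. To identify the class, take $k$ to be the indicator function of $\{\pm\alpha\}$, and $\gamma$ fixing $F_{\pm\alpha}$. Then $\eta_{\omega_\gamma}(\gamma k)=-1$ exactly when $\gamma_\omega\alpha=-\alpha$.

\begin{prop}\label{LIN}
There is a bijection between
\begin{itemize}
\item the $\hat V$-conjugacy classes of parameters $\phi\colon\Weil_F\to\hat N\rtimes\Weil_F$ lying over $\omega$, and
\item the characters $\xi$ of $R$ with $\xi|_C=\sgn$.
\end{itemize}
Conjugating $\phi$ by $\dot w$ transports $\xi$ by $w$. The bijection is functorial for homomorphisms of groups $\alg D$ that induce the identity on adjoint groups. The central character of $\phi$ is the restriction of $\xi$ to the center of $D$, embedded in $R$ with all $d_\alpha=1$.
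\end{prop}
\begin{proof}
There is an exact sequence of dual tori $1\to\hat V\to\hat R\to\hat C\to1$. By (E1) and (E2), the rule $\dot w\mapsto w\cdot\eta_w$ extends the inclusion of $\hat V$ to a $\Gamma$-equivariant embedding $\hat N\to\hat R\rtimes W$. It identifies the parameters $\phi$ with those cocycles $\Weil_F\to\hat R$ whose image in $\hat C$ equals the cocycle of (E3).

Every class in $H^1(\Weil_F,\hat R)$ lying over the class of (E3) contains such a cocycle. Two such cocycles in one class differ by the coboundary of an element whose image lies in $\hat C^\Gamma$. This group is connected because $\alg C$ is induced, so $\hat R^\Gamma$ maps onto it. Hence the two cocycles are $\hat V$-conjugate. The bijection now follows from Langlands' theorem for $\alg R$ \cite{Lan}.

Equivariance and functoriality are clear from the construction. If the center of $\alg D$ is a torus, the last statement holds because every $\eta_w$ is trivial where $k=0$. In general, the central character is defined by embedding $\alg D$ in a group whose center is a torus and lifting $\phi$ \cite[10.1]{Bor}. Any extension of $\xi$ provides such a lift.
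\end{proof}

\subsection{The L-group}

The group $\alg H_2=\alg H_{sc}\rtimes\alg T^\#$ maps onto $\alg H$ by multiplication. The kernel is the central induced torus $\alg T^\#_{sc}$, embedded by $t\mapsto(t^{-1},t)$. Dually, $\hat H$ is the kernel of a surjection from $\hat H_2$ to the dual torus of $\alg T^\#_{sc}$.

Choose a genuine character $\theta_T$ of $\tilde T^\#$, and a cocycle $c$ representing the character $(\theta_T\circ\sigma)^{-1}$ of $T^\#_{sc}$.

\begin{defn}
The L-group $\LG$ is the group of those $g\rtimes\gamma\in\hat H_2\rtimes\Weil_F$ for which $g$ maps to $c(\gamma)$. It is an extension of $\Weil_F$ by $\hat H$. A \emph{parameter} is a continuous homomorphic section with semisimple values, and equivalence is $\hat H$-conjugacy.
\end{defn}

Since $\alg T^\#_{sc}$ is induced, equivalence classes of parameters are the same as equivalence classes of parameters of $\alg H_2$ with central character $(\theta_T\circ\sigma)^{-1}$ on $T^\#_{sc}$. Multiplying $\theta_T$ by a character of $T^\#$ twists these by the inverse character of $H_2\to T^\#$. This identifies the sets of parameters for different choices of $\theta_T$.

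The \emph{central character} $\zeta_\phi$ is the genuine character of $\tilde Z^\#$ obtained by multiplying $\theta_T$ with the central character of $\phi$ as a parameter of $\alg H_2$. Here $\alg Z^\#$ is embedded in the second factor of $\alg H_2$.

\begin{rem}
This L-group is forced by two requirements. It must contain the L-group of $\tilde T$, and the parameter of a genuine character $\theta$ of $\tilde T^\#$ must act on $\hat H$ through the parameter of $\theta\circ\sigma$. Given these, the parameter of $\theta_T$ presents it as the semidirect product above. For split $\alg G$, Weissman's L-group meets both requirements \cite{GG,Gao}. For nonsplit $\alg G$ we take the above as the definition, and do not write out a comparison with the gerbes of \cite{W3,Zh}.
\end{rem}

\section{The Base-Point}

No tameness is assumed in this section. We fix:
\begin{itemize}
\item a maximal torus $\alg S\subset\alg G$, and $h\in\alg G_{sc}(\Fs)$ with $\alg S=h\alg Th^{-1}$;
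\item the cocycle $x_\gamma=h^{-1}\gamma(h)\in\alg N(\Fs)$, and its image $\omega_\gamma\in W$.
\end{itemize}
Through $\Int(h)$, the invariants of the extension of $\alg S$ are those of $\alg T$, with $\gamma$ acting by $\Int(x_\gamma)\circ\gamma$.

\subsection{Two semidirect products}

Put $\alg G_1=\alg G_{sc}\rtimes\alg T_{ad}$, with the extension $\alg G_1'=\alg G'_{sc}\rtimes\alg T_{ad}$. We write a cocharacter $(v,y')$ of $\alg T_{sc}\times\alg T_{ad}$ in the coordinates $(y,y')$, where $y=v+y'$. Then $W$ acts on $y$ alone. The quadratic form is $Q(y)-Q(y')$, with $Q$ extended rationally from $Y_{sc}$. Pairing with simple coroots and with fundamental coweights shows that the sharp lattice is
$$Y_1^\#=\{(y,y')\in Y^\#_{ad}\times Y^\#_{ad}:\ y-y'\in Y^\#_{sc}\}.$$
This is the cocharacter lattice of $\alg H_1=\alg H_{sc}\rtimes\alg T^\#_{ad}$.

Put $\alg G_2=\alg G_{sc}\rtimes\alg T$. It maps to $\alg G$ by multiplication, and also to $\alg T$ and to $\alg G_1$. The extension $\alg G'_{sc}$ has no automorphisms, so $\alg T'$ acts on it through $\alg T_{ad}$. Multiplication $\alg G'_{sc}\rtimes\alg T'\to\alg G'$ therefore gives an isomorphism between extensions pulled back to $\alg G_2$:
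\begin{equation}\label{baer}
\alg G'\cong\alg T'+\alg G_1' .
\end{equation}

\subsection{An equivariant division}

Let $\Lambda=\Lambda_{Y_1^\#}$, with elements $\lambda=(y,y',k)$. Let $\tilde\Lambda$ be the pullback to $\Lambda$ of the second invariant of $\alg G_1'$. The group $\alg N(\Fs)\rtimes\Gamma$ acts on it. For $t=\mu(u)\in\alg T_{sc}(\Fs)$, put
$$\delta(t)(\lambda)=u^{\pm B(\mu,y)/n},$$
with the sign of \eqref{conjt}. Thus $t$ acts on $\tilde\Lambda$ by $\delta(t)^n$.

\begin{prop}\label{DIV}
There is a division $\tilde\Lambda''\to\tilde\Lambda$ with a compatible action of $\alg N(\Fs)\rtimes\Gamma$, in which $t\in\alg T_{sc}(\Fs)$ acts by $\delta(t)$. Up to isomorphism, the division constructed below is independent of the pinning.
\end{prop}
\begin{proof}
The second invariant of $\alg G_1'$ is commutative over $Y_1^\#$. Define a splitting $s$ of it by $s(\tilde\alpha^\vee,0)=e_\alpha$ for $\alpha\in\Delta$, and $s(y',y')=y'(z)$, an element of the factor $\alg T_{ad}$. The splitting is $\Gamma$-equivariant. By \eqref{conjw},
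$$\Int(\dot s_\alpha)\,s(\lambda)=s(\lambda)\,e_\alpha^{-\langle\tilde\alpha,y\rangle}=s(s_\alpha\lambda).$$

Let $\alg H'_{sc}$ be the extension of $\alg H_{sc}$ with form $Q/n$. Let $\tilde\Lambda''$ be the pullback to $\Lambda$ of the second invariant of $\alg H'_{sc}\rtimes\alg T^\#_{ad}$. It has the required commutator. In that second invariant, the elements $-1$, $h_{\tilde\alpha}(z)$ for $\alpha\in\Delta$, and $y'(z)$ for $y'\in Y^\#_{ad}$ generate a double cover of $Y_1^\#$. Let $\Sigma\subset\tilde\Lambda''$ be its pullback. Since $n$ is even, there is a homomorphism
$$\tilde\Lambda''\to\tilde\Lambda,\qquad u\tilde\lambda\mapsto u^ns(\lambda)\qquad(u\in F^{s\times},\ \tilde\lambda\in\Sigma).$$

The Tits elements of $\alg H_{sc}$ act on $\tilde\Lambda''$ by conjugation, together with the permutation of the coordinates $k$. They satisfy the braid relations, and they preserve $\Sigma$ by \eqref{conjw}. By \eqref{conjt}, the square of the one attached to $\alpha$ acts by $(-1)^{m_\alpha n_\alpha\langle\tilde\alpha,y\rangle}$.

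Let $\dot s_\alpha\in\alg N$ act on the fibre over $\lambda$ by this conjugation multiplied by $\eta^{\nn+1}_{s_\alpha}(\lambda)$. The braid relations persist, by (E1). By (E2), the square now acts by
$$(-1)^{(m_\alpha n_\alpha+n_\alpha+1)\langle\tilde\alpha,y\rangle}=(-1)^{m_\alpha\langle\tilde\alpha,y\rangle}=\delta(\alpha^\vee(-1))(\lambda).$$
The first equality holds because $m_\alpha$ and $n_\alpha$ are not both even. Since $\delta$ is $W\rtimes\Gamma$-equivariant, all relations of $\alg N(\Fs)\rtimes\Gamma$ are satisfied. The elements $\dot s_\alpha$ and $\gamma$ preserve both $\Sigma$ and $s$, so the map to $\tilde\Lambda$ is equivariant.

Any other pinning with the same Borel pair is the conjugate of ours by some $t\in T_{ad}$. Its division is obtained from ours by composing with $\Int(t)$, and letting $x\in\alg N$ act as $t^{-1}xt$ did. Let $\delta_t$ be the $\Gamma$-invariant element of $\Hom(\Lambda,F^{s\times})$ that depends multiplicatively on $t$, and equals $u^{\pm B(\mu,y-y')/n}$ for $t=\mu(u)$. Then $\Int(t)$ acts on $\tilde\Lambda$ by $\delta_t^n$. Moreover, conjugating the action of $x$ by $\delta_t$ gives the action of $t^{-1}xt$, because $B(\mu,y-wy)=B(\mu-w^{-1}\mu,y)$. So $\delta_t$ is an equivariant isomorphism between the two divisions.
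\end{proof}

This proposition and its proof are valid over any base field. We will also use it over $\Fu$.

\subsection{The base-point character}

Let $\alg R_1$ and $\alg R_2$ be the tori attached in Section \ref{RV} to $(\alg H_1,\omega)$ and $(\alg H_2,\omega)$. The torus $\alg R_i$ maps to the maximal torus of $\alg G_i$ containing $\alg S_{sc}$. In particular $\alg R_1$ inherits an extension from $\alg G_1'$. Twisting Proposition \ref{DIV} by the cocycle $x_\gamma$ gives a division of this extension over $F$.

\begin{defn}
The \emph{base-point} $\beta$ is the character of this division. It is a genuine character of $\tilde R_1$.
\end{defn}

The torus $\alg R_2$ maps to $\alg S^\#$, to $\alg T^\#$ and to $\alg R_1$. The kernel of the first map is the induced torus $\alg T^\#_{sc}\times\alg C$, given by $y=0$. By \eqref{baer}, the product $\theta_T\beta$ is a genuine character of the pullback of $\tilde S$ to $R_2$. That pullback is tautologically split over $T^\#_{sc}\times C$.

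\begin{lem}\label{kernel}
The character $\theta_T\beta$ restricts to $\theta_T\circ\sigma$ on $T^\#_{sc}$, and to $\sgn^{\nn+1}$ on $C$.
\end{lem}
\begin{proof}
Where $y=0$, the characters $\delta(t)$ are trivial, and so is conjugation by the Tits elements of $\alg H_{sc}$, by \eqref{conjw}. On $\alg C$ the division is therefore the trivial one twisted by the signs $\eta^{\nn+1}_{\omega_\gamma}$. Now (E3) and Lemma \ref{signdiv} give the second claim.

On $\alg T^\#_{sc}$ there is no twist. The lifts $\tilde\alpha^\vee(z)h_{\tilde\alpha}(z)^{-1}$ of the basis vectors $(0,\tilde\alpha^\vee)$ are permuted by $\Gamma$, and they map to $\tilde\alpha^\vee(z)e_\alpha^{-1}$. Under \eqref{baer}, the sum of this element and the element $e_\alpha$ for $\alg T'$ is $1$. By Lemma \ref{basis}, our division is the negative of the one defining $\sigma$. This gives the first claim.
\end{proof}

\subsection{Parameterization}

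Let $\chi$ be $\chi$-data for $\alg S$, and let $\theta$ be a genuine character of $\tilde S^\#$. Put
\begin{equation}\label{xi}
\xi=\theta\cdot(\theta_T\beta)^{-1}\cdot\chi^{\nn}.
\end{equation}
This is a character of $R_2$. By Lemma \ref{kernel}, it restricts to $\sgn$ on $C$ and to $(\theta_T\circ\sigma)^{-1}$ on $T^\#_{sc}$. Proposition \ref{LIN} for $\alg H_2$ thus attaches to it a parameter $\phi(\alg S,\theta,\chi)$ with values in $\LG$.

\begin{thm}\label{EMB}
The map $\theta\mapsto\phi(\alg S,\theta,\chi)$ is a bijection from the genuine characters of $\tilde S^\#$ to the $\hat T^\#$-conjugacy classes of parameters that normalize $\hat T^\#$ and lie over $\omega$. The equivalence class of $\phi(\alg S,\theta,\chi)$ depends only on the $G$-conjugacy class of $(\alg S,\theta,\chi)$. Its central character is $\theta|_{\tilde Z^\#}$.
\end{thm}
\begin{proof}
The map $R_2\to S^\#$ is onto, with kernel $T^\#_{sc}\times C$. So \eqref{xi} gives each character with the stated restrictions exactly once. This proves bijectivity.

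Changing $h$ by an element of $\alg N(\Fs)$ transports $\xi$ by an element of $W$, since the division is $\alg N(\Fs)$-equivariant. Changing the pinning has no effect, by Proposition \ref{DIV}. Changing $\theta_T$ is absorbed by the identification of the sets of parameters.

Since $\alg T_{sc}$ is induced, $G_2\to G$ is onto, so $G$ is generated by $T$ and the image of $G_{sc}$. Conjugation by $g\in G_{sc}$ replaces $h$ by $gh$ and leaves $x_\gamma$ unchanged. Conjugation by an element of $T$ fixes $\theta_T$, and carries the construction to the one for another pinning. This proves invariance under $G$.

Finally, $\alg Z^\#\subset\alg R_2$ has trivial image in $\alg R_1$, and \eqref{baer} is the tautological identification there. Hence $\xi=\theta\theta_T^{-1}$ on $Z^\#$, and Proposition \ref{LIN} gives the central character.
\end{proof}

When the extension is trivial, \eqref{xi} becomes $\xi=\theta\chi$. This is the recipe of \cite{K3}.

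\section{Genuine Supercuspidal Representations}

For the rest of the paper we assume:
\begin{itemize}
\item $\alg G$ splits over a tamely ramified extension, and $p\nmid2n|W|$;
\item $\theta_T$ is trivial on the maximal pro-$p$ subgroup of $T^\#$.
\end{itemize}
Subscripts $0$ and $0+$ on the points of a torus denote the parahoric subgroup and its pro-$p$ radical.

\subsection{Tame elliptic pairs}\label{pairs}

Let $\alg S$ be an elliptic maximal torus, split by a tame extension $E/F$. Let $\tau$ be an irreducible genuine representation of $\tilde S$. The pro-$p$ group $S_{0+}$ is central in $\tilde S$, so it acts by a character $\theta_+$. Put
$$\Phi_0=\{\alpha:\ \theta_+\circ N_{E/F}\circ\alpha^\vee\text{ is trivial on }1+\mathfrak p_E\}.$$
This is the root system of a twisted Levi subgroup $\alg G^0$ \cite[\S3.6]{K1}. Let $W_0$ be its Weyl group. We call $(\alg S,\tau)$ a \emph{tame elliptic pair} if $I$ preserves a positive system in $\Phi_0$. Equivalently, $\alg S$ is maximally unramified in $\alg G^0$.

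In this situation the following facts hold \cite[\S3.4]{K1}. The torus $\alg S$ determines a vertex $x$ of the reduced building of $G^0$. Let $\mathsf G$ be the reductive quotient at $x$. Then $S\cap G^0_{x,0}=S_0$ and $S\cap G^0_{x,0+}=S_{0+}$, and $S_0/S_{0+}=\mathsf S(\ff)$ for an elliptic maximal torus $\mathsf S\subset\mathsf G$. Every rational element of the Weyl group of $\mathsf S$ is represented by an element of $G^0_{x,0}$ normalizing $\alg S$. Two such tori $\alg S$ with the same $x$ and the same $\mathsf S$ are $G^0_{x,0+}$-conjugate.

\subsection{The wild part}\label{wild}

Extend $\theta_+$ to a character of $S$, and take a Howe factorization \cite[Proposition 3.6.7]{K1}. It consists of twisted Levi subgroups $\alg G^0\subset\dots\subset\alg G^d=\alg G$ and generic characters $\psi_i$ of $G^i$, trivial on the image of $G^i_{sc}$. The character $\psi=\prod\psi_i|_{G^0}$ agrees with $\theta_+$ on $S_{0+}$.

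Yu \cite{Yu1} attaches to these data pro-$p$ groups $K_+\subset K^+$, the group $K=G^0_xK^+$ with $K/K^+=G^0_x/G^0_{x,0+}$, and a representation $\kappa$ of $K$. Here $G^0_x$ is the stabilizer of $x$, and we include the characters $\psi_i$ in $\kappa$. The representation $\kappa$ is irreducible on $K^+$. On $K_+$ it is a multiple of a character $\hat\psi$ extending $\psi|_{G^0_{x,0+}}$. The center of $G$ acts by $\psi$. We twist $\kappa$ by the canonical sign character of $K/K^+$ from \cite[\S4.1]{FKS}, which is trivial on the center.

We need three facts about two such sets of data, the second marked by primes. None of them involves the cover.
\begin{enumerate}
\item[(Y1)] If $g\in G$ intertwines $\hat\psi'$ with $\hat\psi$, then some $g_1\in KgK'$ conjugates $\alg G'^0$ to $\alg G^0$, and $\psi'$ to $\psi$ times a character of depth zero. If the two sets of data are equal, one can take $g_1\in G^0$.
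\item[(Y2)] Suppose that $\alg G'^0=\alg G^0$, that $\psi'/\psi$ has depth zero, and that $x'=x$. Then $K'=K$ and $\kappa'\cong\kappa\otimes\psi'/\psi$.
\item[(Y3)] Suppose that $\alg G'^0=\alg G^0$ and that $\psi'/\psi$ has depth zero, but $x'\ne x$. Then some subgroup $U\subset G^0_{x,0}\cap G^0_{x',0+}$ maps onto the $\ff$-points of the unipotent radical of a proper parabolic subgroup of $\mathsf G$, and acts by $\hat\psi'$ on the $\hat\psi'$-isotypic subspace of $\kappa|_{K^+\cap K'_+}$.
\end{enumerate}
For (Y1), see \cite[Proposition 4.1 and Theorem 9.4]{Yu1}, and \cite[Proposition 5.7]{HM} as applied to $\alg G\times\alg G$ in the proof of \cite[Theorem 6.6]{HM}. For (Y2), see \cite[Lemma 3.6.6]{K1} and the proof of \cite[Proposition 4.24]{HM}. The technical hypothesis of \cite{HM} is removed in \cite[\S3.5]{K1}. For (Y3), see the proof of \cite[Theorem 3.1]{Fin}. The isotypic subspace there is the space of invariants of an isotropic subspace in a Heisenberg--Weil representation, and $U$ acts through the unipotent radical of the stabilizer of that subspace.

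\subsection{The depth-zero part}

Put $\tau_0=\tau\otimes\psi^{-1}$. It is a representation of the first of the groups
$$\mathcal S=\tilde S/S_{0+}\ \subset\ \mathcal G=\tilde S\,\tilde G^0_{x,0}/G^0_{x,0+}.$$
Neither group need be the group of points of a connected algebraic group, and $\mathcal S$ need not be abelian. We reduce to ordinary Deligne--Lusztig theory as follows.

Let $\mathsf G_{sc}$ be the simply connected cover of the derived group of $\mathsf G$. The group $\mathsf G_{sc}(\ff)$ is generated by $p$-elements, and its Schur multiplier is a $p$-group \cite{St2}. So it lifts uniquely to $\mathcal G$. The group $S$ acts on $\mathsf G_{sc}$ and fixes $\mathsf S_{sc}$ pointwise, so it acts through $\mathsf S_{ad}(\ff)$. We obtain a homomorphism $\mathcal G\to\mathsf G_{ad}(\ff)$. By uniqueness of the lift, the image of $\mathsf S_{sc}(\ff)$ is central in $\mathcal S$. Let $\theta_{sc}$ be the character by which it acts in $\tau_0$.

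\begin{defn}
The pair $(\alg S,\tau)$ is \emph{cuspidal} if there is no rational $w\ne1$ in the Weyl group of $\mathsf S$ such that $\theta_{sc}(w(t)t^{-1})=1$ for all $t\in\mathsf S_{ad}(\ff)$.
\end{defn}

Embed $\mathsf G_{sc}$ as the derived group of a group $\mathsf G_1$ with connected center. Let $\mathsf S_1\supset\mathsf S_{sc}$ be the resulting maximal torus, and extend $\theta_{sc}$ to a character $\theta_1$ of $\mathsf S_1(\ff)$. As $\mathsf S_1(\ff)\to\mathsf S_{ad}(\ff)$ is onto, the pair is cuspidal exactly when $\theta_1$ is in general position. Assume this. Then the Deligne--Lusztig character of $(\mathsf S_1,\theta_1)$ is, up to sign, an irreducible cuspidal representation $\mathrm{DL}(\theta_1)$ \cite[6.8, 8.3]{DL}.

Form the fibre products
$$\mathcal G_1=\mathcal G\times_{\mathsf G_{ad}(\ff)}\mathsf G_1(\ff),\qquad\mathcal S_1=\mathcal S\times_{\mathsf S_{ad}(\ff)}\mathsf S_1(\ff).$$
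They have a common quotient $A=\mathcal G_1/\mathsf G_{sc}(\ff)=\mathcal S_1/\mathsf S_{sc}(\ff)$. On $\mathcal S_1$ we can write $\tau_0=\theta_1\otimes\tau_A$, with $\tau_A$ a representation of $A$. The kernel of $\mathcal G_1\to\mathcal G$ acts trivially on $\mathrm{DL}(\theta_1)\otimes\tau_A$. This defines a representation $\mathrm{DL}(\tau_0)$ of $\mathcal G$, independent of the choices of $\mathsf G_1$ and $\theta_1$. Inflate it, and let $\rho$ be the representation of $\tilde G^0_x$ induced from it. As $\alg S$ is elliptic, $\rho$ is finite-dimensional. It is semisimple, and it has no nonzero vector fixed by a group $U$ as in (Y3).

\begin{lem}\label{depth0}
Let $(\alg S,\tau)$ and $(\alg S',\tau')$ be cuspidal pairs with the same $\alg G^0$, $x$ and $\psi$. The dimension of $\Hom(\rho',\rho)$ is the number of cosets in $G^0_x/S'$ that conjugate the second pair to the first.
\end{lem}
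\begin{proof}
By Mackey's formula, we must consider intertwiners from the $g$-conjugate of $\mathrm{DL}(\tau_0')$ to $\mathrm{DL}(\tau_0)$, for $g\in G^0_x$. On $\mathsf G_{sc}(\ff)$, these representations are multiples of Deligne--Lusztig characters for $g\mathsf S'g^{-1}$ and $\mathsf S$. If there is a nonzero intertwiner, the two tori are rationally conjugate, by the orthogonality relations. Changing $g$ within its double coset, we may assume that $g\alg S'g^{-1}=\alg S$. It therefore suffices to show, when $\alg S'=\alg S$, that
$$\Hom_{\mathcal G}(\mathrm{DL}(\tau_0'),\mathrm{DL}(\tau_0))\cong\bigoplus_w\Hom_{\mathcal S}(w\tau_0',\tau_0),$$
where $w$ runs over the rational Weyl group of $\mathsf S$.

The abelian group $\mathsf G_1(\ff)/\mathsf G_{sc}(\ff)$ acts on $\Hom_{\mathsf G_{sc}(\ff)}(\mathrm{DL}(\theta_1'),\mathrm{DL}(\theta_1))$. By the orthogonality relations for $\mathsf G_1$, this space is the sum of the characters $\theta_1/w\theta_1'$, over those $w$ with $w\theta'_{sc}=\theta_{sc}$. Tensor with $\Hom(\tau_A',\tau_A)$ and take $A$-invariants. The result is the displayed formula.
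\end{proof}

\subsection{Induction}

For a cuspidal pair, define
$$\pi(\alg S,\tau)=\cInd_{\tilde K}^{\tilde G}(\rho\otimes\kappa).$$
By (Y2), a change of Howe factorization twists $\rho$ and $\kappa$ by inverse characters. So $\pi(\alg S,\tau)$ depends only on the pair.

\begin{thm}\label{REP}
The representation $\pi(\alg S,\tau)$ is a nonzero finite direct sum of irreducible genuine supercuspidal representations. It is irreducible if the stabilizer of $(\alg S,\tau)$ in $G$ is $S$. If two such representations have a common constituent, then the pairs are $G$-conjugate.
\end{thm}
\begin{proof}
Suppose that $g$ intertwines $\rho'\otimes\kappa'$ with $\rho\otimes\kappa$. The cover splits uniquely over $K_+\cap gK'_+g^{-1}$, so $g$ intertwines $\hat\psi'$ with $\hat\psi$. Replace $g$ by the element $g_1$ of (Y1), and conjugate the second pair by it. Now $\alg G'^0=\alg G^0$, the character $\psi'/\psi$ has depth zero, and there is a nonzero $\tilde K\cap\tilde K'$-map $\rho'\otimes\kappa'\to\rho\otimes\kappa$.

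Suppose that $x'\ne x$, and take $U$ as in (Y3). Both $U$ and $K^+\cap K'_+$ lie in $K'_+$, so they act on the image of the map by $\hat\psi'$. By (Y3), the image lies in $\rho^U\otimes\kappa$, which is zero. Hence $x'=x$. By (Y2) we may use the same $\psi$ and $\kappa$ for both pairs. Since $\kappa$ is irreducible on $K^+$, we get $\Hom(\rho',\rho)\ne0$, and Lemma \ref{depth0} shows that the pairs are conjugate.

When the two pairs are equal, we can take $g_1\in G^0$, and the argument shows that $g_1$ fixes $x$. So only elements of $K$ intertwine $\rho\otimes\kappa$. The group $\tilde K$ is open, and compact modulo the center of $\tilde G$. By the usual criterion, each irreducible summand of $\rho\otimes\kappa$ induces to an irreducible supercuspidal representation. If the stabilizer of the pair is $S$, then $\rho$ is irreducible by Lemma \ref{depth0}. Finally, a common constituent of two such representations gives an intertwining element $g$, by Frobenius reciprocity and Mackey's formula.
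\end{proof}

\section{Non-Singular Pairs}

\subsection{The parameter of a pair}

Let $(\alg S,\tau)$ be a tame elliptic pair, and let $\theta$ be the character by which $\tilde S^\#$ acts in $\tau$. We use the $\chi$-data attached to $(\alg S,\theta_+)$ in \cite[\S4.2]{FKS}, which are denoted $\chi''$ there. Only the following properties will be needed.
\begin{enumerate}
\item[(X1)] Each $\chi_\alpha$ is tamely ramified.
\item[(X2)] The data are compatible with stable conjugation of $(\alg S,\theta_+)$. In particular they are invariant under rational elements of $W_0$, since these fix $\theta_+$.
\item[(X3)] Outside $\Phi_0$, they are inflated from the set of $W_0$-orbits. That is, $\chi_\alpha=\chi_o\circ N_{F_\alpha/F_o}$ for $\alpha$ in the orbit $o$, where the $\chi_o$ are $\chi$-data for the set of orbits.
\end{enumerate}
Put $\phi(\alg S,\tau)=\phi(\alg S,\theta,\chi)$.

\begin{lem}\label{wildpar}
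For any tame torus $\alg S$ and tame $\chi$-data, the restriction of $\phi(\alg S,\theta,\chi)$ to $P$ is the homomorphism $P\to\hat T^\#$ attached to $\theta|_{S^\#_{0+}}$. The roots of $\hat H$ that are trivial on it are those indexed by $\Phi_0$.
\end{lem}
\begin{proof}
For a tame torus, the restriction of a character to the maximal pro-$p$ subgroup corresponds to the restriction of its parameter to $P$ \cite[Theorem 7.10]{Yu2}. The characters $\theta_T$, $\beta$ and $\chi^{\nn}$ are trivial on that subgroup of $R_2$. This gives the first claim. The second follows from functoriality for the maps $N_{E/F}\circ\tilde\alpha^\vee$, since $S^\#_{0+}\to S_{0+}$ is an isomorphism and $p\nmid n_\alpha$.
\end{proof}

\begin{defn}
A tame elliptic pair with parameter $\phi$ is \emph{non-singular} if $\Cent(\phi(I),\hat H)^\circ\subset\hat T^\#$.
\end{defn}

The parameter of a non-singular pair is supercuspidal, because $\alg S$ is elliptic. We now prove that non-singular pairs are cuspidal. The idea is to express both conditions by commutators, which the base-point does not see.

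\subsection{Descent to the twisted Levi subgroup}

Choose $h$ so that $\Phi_0$ is spanned by a subset $\Delta_0\subset\Delta$. Over $\Fu$, the group $\alg G^0$ has a pinning containing $\alg S$. We can arrange that $\Int(h)$ carries the standard pinning of the standard Levi subgroup to this one.

Write $\omega_\gamma=\omega^0_\gamma\omega^1_\gamma$, where $\omega^0_\gamma\in W_0$ and $\gamma_*=\omega^1_\gamma\gamma$ preserves $\Delta_0$. Lengths add in this product, and $\omega^0$ is trivial on $I$. In each of $\alg G$, $\alg H$ and $\hat H$, the element $\dot\omega^1_\gamma\gamma$ preserves the pinning of the standard Levi subgroup \cite[9.3.5]{Spr}. For $\gamma\in I$, it follows that $x_\gamma$ is $\dot\omega^1_\gamma$ times a central element of the Levi subgroup.

Consider the coroot lattice of $\{\tilde\alpha:\alpha\in\Phi_0\}$, the analogue of $Y_1^\#$ for this root system, and its coweight lattice. With the action $\gamma_*$ and the cocycle $\omega^0$, Section \ref{RV} attaches to them three tori
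$$\alg R^0_{sc}\to\alg R^0_1\to\alg R^0_{ad}.$$
Let $\hat L\subset\hat H$ be the standard Levi subgroup for $\Delta_0$. The action of $\phi=\phi(\alg S,\tau)$ on $\hat L_{ad}$ defines a parameter $\phi^0\colon\Weil_F\to\hat L_{ad}\rtimes\Weil_F$ lying over $\omega^0$. Let $\xi^0$ be the character of $R^0_{sc}$ attached to it by Proposition \ref{LIN}.

\begin{lem}\label{descent}
We have $\xi^0=\theta\cdot(\beta^0)^{-1}\cdot(\chi|_{\Phi_0})^{\nn}$, where $\beta^0$ is the character of a division of the extension of $\alg R^0_{sc}$. Over $\Fu$, this division is the restriction of the one given by Proposition \ref{DIV} for the pinned group $\alg G^0_{sc}$.
\end{lem}
\begin{proof}
Let $\alg R_\dag$ be the subtorus of $\alg R_2$ defined by $y'=0$ and $y\in\sum_{\alpha\in\Phi_0}\ints\tilde\alpha^\vee$. Forgetting the $k_\alpha$ with $\alpha\notin\Phi_0$ gives a map $\alg R_\dag\to\alg R^0_{sc}$. Its kernel is induced, so it is onto on $F$-points.

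For a $W_0$-orbit $o$ outside $\Phi_0$, put $k_o=\sum_{\alpha\in o}k_\alpha$. Then $k_o-k_{-o}=\langle\sum_{\alpha\in o}\tilde\alpha,y\rangle=0$. So the $k_o$ define a map from $\alg R_\dag$ to the induced torus $\alg C_\dag=\prod\Res_{F_{\pm o}/F}\alg G_m$. Let $\sgn_\dag^f$ be the analogue of $\sgn^f$ on $C_\dag$.

The roots in an orbit $o$ are all positive or all negative. Hence, on the lattice of $\alg R_\dag$, the sign $\eta^f_{\omega_\gamma}$ is a product of two factors: the corresponding sign for $(\Phi_0,\omega^0)$, and a sign depending only on the $k_o$. As in (E3), the second factor is a cocycle for $\alg C_\dag$ representing $\sgn^f_\dag$.

Taking $f=1$ in this factorization, the construction in Proposition \ref{LIN} gives $\xi=\xi^0\sgn_\dag$ on $R_\dag$. Taking $f=\nn+1$ and deleting the second factor, we get a division on $\alg R^0_{sc}$. Let $\beta^0$ be its character. By Lemma \ref{signdiv}, $\beta=\beta^0\sgn_\dag^{\nn+1}$ on $R_\dag$. By (X3), $\chi^{\nn}=(\chi|_{\Phi_0})^{\nn}\sgn_\dag^{\nn}$ on $R_\dag$. Substituting in \eqref{xi}, the characters $\sgn_\dag$ cancel.

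For $\gamma\in I$, the torus part of $x_\gamma$ is central in the Levi subgroup, so $\delta$ of it is trivial on the lattice of $\alg R^0_{sc}$. The Tits part permutes the $h_{\tilde\alpha}(z)$ for $\alpha\in\Delta_0$, and the remaining sign is trivial. This is the action of $I$ in Proposition \ref{DIV} for $\alg G^0_{sc}$.
\end{proof}

\subsection{Commutators}

Let $\nu\in G^0_{sc}$ normalize $\alg S$, with image $w\in W_0$. There is a homomorphism $\alg R^0_{ad}\to\alg R^0_{sc}$ over $F$, given by $r\mapsto w(r)r^{-1}$. A point $r\in\alg R^0_{ad}(\Fu)$ has an image $t$ in the adjoint group of $\alg G^0$, and $t$ acts on the extension of $\alg G^0_{sc}$. For any lift $\tilde\nu$ of $\nu$, the element $\tilde\nu\cdot t(\tilde\nu)^{-1}$ lies over the image of $w(r)r^{-1}$. It thus defines an element $[\nu,r]\in(R^0_{sc})^t$. The map $r\mapsto[\nu,r]$ commutes with Frobenius. For rational $r$, we use the same notation for the image in $\tilde R^0_{sc}$.

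\begin{lem}\label{comm}
For $r\in(R^0_{ad})_0$, we have $\beta^0([\nu,r])=1$. Consequently
$$\xi^0(w(r)r^{-1})=\theta([\nu,r]).$$
\end{lem}
\begin{proof}
Apply Proposition \ref{DIV} to $\alg G^0_{sc}$ over $\Fu$. It gives a division on $\alg R^0_1$ over $\Fu$, on which $\nu$ acts. Over $\Fu$, this torus contains $\alg R^0_{sc}$ as the locus $y'=0$, and $\alg R^0_{ad}$ as the locus $y'=y$. Lift $r$ to an element $r''$ of the tame cover of the division, and put $c(r)=\nu(r'')\,r''^{-1}$. By Lemma \ref{descent}, $c(r)$ is a preimage of $[\nu,r]$ in the tame cover of the division defining $\beta^0$.

Over the parahoric subgroup of a torus over $\Fu$, a tame cover is commutative. Indeed, this subgroup is divisible by every integer prime to $p$, and some prime-to-$p$ power of each element lies in a pro-$p$ group, hence is central in the cover. So $c$ is a homomorphism on $\alg R^0_{ad}(\Fu)_0$.

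The homomorphisms $c$ and $\Fr\circ c\circ\Fr^{-1}$ both lift $[\nu,\cdot\,]$. Their ratio is a homomorphism from an $n$-divisible group to $\mu_n$, so it is trivial. For rational $r$, the element $c(r)$ is therefore fixed by Frobenius. By Section \ref{tame}, $\beta^0([\nu,r])=1$. The last formula follows from Lemma \ref{descent}, since $(\chi|_{\Phi_0})^{\nn}$ is trivial on $w(r)r^{-1}$ by (X2).
\end{proof}

\begin{thm}\label{NS}
Every non-singular pair is cuspidal.
\end{thm}
\begin{proof}
Suppose that $(\alg S,\tau)$ is not cuspidal, and let $w\ne1$ witness this. Represent $w$ by an element $\nu$ of the parahoric subgroup of $G^0_{sc}$ at $x$ that normalizes $\alg S$ and whose reduction comes from $\mathsf G_{sc}(\ff)$. An element $r\in R^0_{ad}$ acts on $\mathsf G_{sc}$ through some $\bar t\in\mathsf S_{ad}(\ff)$, and this action respects the unique lift of $\mathsf G_{sc}(\ff)$. So the image of $[\nu,r]$ in $\mathcal S$ is the lift of $w(\bar t)\bar t^{-1}$. As $\psi$ is trivial on $G^0_{sc}$, we get
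$$\theta([\nu,r])=\theta_{sc}(w(\bar t)\bar t^{-1})=1 .$$
By Lemma \ref{comm}, $\xi^0(w(r)r^{-1})=1$ for all $r\in(R^0_{ad})_0$.

Extend $\xi^0$ to a character $\xi^1$ of $R^0_1$. Then $\xi^1$ and its transport by $w$ agree on $(R^0_1)_0$. Their cocycles are therefore cohomologous on $I$, since a character that factors through the Kottwitz homomorphism \cite[\S7]{Kot} has an unramified parameter.

Let $\phi^1\colon\Weil_F\to\hat L_1\rtimes\Weil_F$ be the parameter of $\xi^1$. It lifts $\phi^0$. Here $\hat L_1$ is the group whose character lattice is the analogue of $Y_1^\#$. Its derived group is $\hat L_{sc}$. Its abelianization has character lattice $\{(0,y')\}$, which has a basis permuted by $\Gamma$. The argument of Proposition \ref{LIN}, applied to $I$, shows that $\phi^1(I)$ is centralized by an element $g\in\hat L_1$ representing $w$.

The $I$-fixed points of the abelianization are connected, so they lift to $I$-fixed points of the center of $\hat L_1$. We may thus take $g\in\hat L_{sc}$. By Lemma \ref{wildpar}, $I$ acts on $\hat L_{sc}$ through a finite cyclic group. Its fixed subgroup is connected, by Steinberg's theorem \cite[8.1]{St1}. The image of $g$ in $\hat H$ therefore lies in $\Cent(\phi(I),\hat H)^\circ$, and it is not in $\hat T^\#$. So the pair fails to be non-singular.
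\end{proof}

\section{L-Packets}

\subsection{The torus of a parameter}

Let $\phi$ be a supercuspidal parameter. The next argument is the same as for linear groups \cite[\S4.1]{K2}.

\begin{lem}\label{torus}
The group $\hat L=\Cent(\phi(P),\hat H)$ is a Levi subgroup, and $\Cent(\phi(I),\hat H)^\circ$ is a torus. The centralizer of this torus in $\hat L$ is a maximal torus. It is normalized by $\phi$, and lies in a Borel subgroup of $\hat L$ normalized by $\phi(I)$.
\end{lem}
\begin{proof}
The cocycle $c$ is trivial on $P$, so $\phi(P)$ is a finite $p$-subgroup of $\hat H$. Such a group normalizes a maximal torus. As $p\nmid|W|$, it lies in that torus, and its centralizer is a Levi subgroup.

Frobenius acts on the derived group of $\Cent(\phi(I),\hat H)^\circ$ with finitely many fixed points, so this derived group is trivial \cite[10.12]{St1}. Inertia acts on $\hat L$ through one automorphism of finite order. Such an automorphism preserves a Borel pair. The connected fixed points of the torus in the pair form a maximal torus of the fixed group, and their centralizer is the torus in the pair \cite[\S\S7--8]{St1}.
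\end{proof}

Conjugate $\phi$ so that this maximal torus is $\hat T^\#$. Then $\phi$ lies over a cocycle $\omega$ that is trivial on $P$. Let $\alg S$ be the twist of $\alg T$ by $\omega$. Since $\phi$ is supercuspidal, $\alg S_{sc}$ is anisotropic.

Let $J$ be the set of $G$-conjugacy classes of embeddings $j=\Int(h)\colon\alg S\to\alg G$ defined over $F$. It is nonempty because $\alg G$ is quasi-split \cite[Lemma 3.2.2]{K1}. As $H^1(F,\alg G_{sc})=1$, it is a torsor for the image of $H^1(F,\alg S_{sc})$ in $H^1(F,\alg S)$. Each $j$ gives a cover $\tilde S_j$.

By Lemma \ref{wildpar}, $\phi|_P$ determines a character $\theta_+$ of $S_{0+}$, and $\Phi_0$ indexes the roots of $\hat L$. By Lemma \ref{torus}, inertia preserves a positive system in $\Phi_0$. So $\theta_+$ determines $\chi$-data, independently of $j$. By Theorem \ref{EMB}, there is a unique genuine character $\theta_j$ of $\tilde S^\#_j$ with $\phi(j\alg S,\theta_j,\chi)=\phi$ up to $\hat T^\#$-conjugacy.

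The torus $\hat T^\#$ is determined by $\phi$. It follows that the non-singular pairs with parameter equivalent to $\phi$ are exactly the conjugates of the pairs $(j\alg S,\tau)$ with $\tau$ lying over $\theta_j$. These pairs are cuspidal, by Theorem \ref{NS}.

\begin{defn}
The packet $\Pi_\phi$ is the set of irreducible constituents of the representations $\pi(j\alg S,\tau)$, for $j\in J$ and $\tau$ lying over $\theta_j$.
\end{defn}

\subsection{Varying the embedding}

An embedding $j$ contributes to the packet exactly when $\theta_j$ is trivial on $M$.

\begin{prop}\label{vary}
As $j$ runs over $J$, the restriction $\theta_j|_M$ runs over all characters of $M$ that agree with $\zeta_\phi$ on $M_Z$. Each occurs equally often.
\end{prop}
\begin{proof}
By Theorem \ref{EMB}, $\theta_j$ agrees with $\zeta_\phi$ on $M_Z$. Fix $j$, and let $j'$ be its twist by a cocycle $a$ with values in $\alg S_{sc}$. Thus $x_\gamma$ is replaced by $a_\gamma x_\gamma$.

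By \eqref{conjt}, the extension of $\alg S$ changes by the extension $\alg E_a$ obtained by twisting the trivial one by $B(a,\cdot)^{\pm1}$. The twist by $\delta(a)$ is a division of the pullback of $\alg E_a$ to $\alg S^\#$. Let $\varrho_a$ be its character. By Proposition \ref{DIV}, the base-point is multiplied by $\varrho_a$. In \eqref{xi}, the characters $\xi$, $\theta_T$ and $\chi^{\nn}$ do not change. Hence
$$\theta_{j'}|_M=\theta_j|_M\cdot\varrho_a|_M .$$

Since $H^1(\Fu,\alg S_{sc})=1$, we may take $a$ to be trivial on $I$. Put $t=a_{\Fr}$. Then $\delta(t)$ is a homomorphism $\alg S^\#\to\alg K_2$ over $\Fu$. Write $\langle t,s\rangle\in\bar\ff^\times$ for its value at $s$ followed by the tame symbol. The Frobenius-fixed points in the tame cover of the division are the pairs $(s,u)$ with $s\in S^\#$ and $u^{q-1}=\langle t,s\rangle^{\pm1}$. For $m\in M$, the pair $(m,u)$ maps to $u^n\in\ff^\times$, whose image in $\mu_n$ is $u^{\pm(q-1)}$. Therefore $\varrho_a(m)=\langle t,m\rangle^{\pm1}$.

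Let $E/\Fu$ be the splitting field of $\alg S$. The norm map $\alg S_{sc}(E)\to\alg S_{sc}(\Fu)$ is onto. Write $t$ as the norm of an element of valuation $\mu\in Y_{sc}$. The extension $E/\Fu$ has residue degree one, so the transfer preserves tame symbols. Also, $m$ has order prime to $p$, and a symbol of two units has trivial tame symbol. By Lemma \ref{transfer}, $\langle t,m\rangle^{\pm1}$ is the value at $m$ of the character $B(\mu,\cdot)/n$ of $\alg S^\#$.

The map $a\mapsto\mu$ is the Tate--Nakayama isomorphism from $H^1(F,\alg S_{sc})$ to the coinvariants of $Y_{sc}$ \cite[\S7]{Kot}. These coinvariants are finite, so every class occurs. Thus $a\mapsto\varrho_a|_M$ is a homomorphism, whose image is generated by the restrictions of the characters $B(\alpha^\vee,\cdot)/n=m_\alpha\tilde\alpha$.

The character $n_\alpha\tilde\alpha=\alpha$ is trivial on $\alg M$, and $m_\alpha$ is prime to $n_\alpha$. So the image is generated by the $\tilde\alpha|_M$. Their common kernel is $M_Z$, so the image is the full character group of $M/M_Z$.
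\end{proof}

\subsection{Parameterization}

\begin{thm}\label{MAIN}
For each supercuspidal parameter $\phi$, the packet $\Pi_\phi$ is a finite set of irreducible genuine supercuspidal representations, and depends only on the equivalence class of $\phi$. Moreover:
\begin{enumerate}
\item The packets of inequivalent parameters are disjoint.
\item $\tilde Z^\#$ acts on each member of $\Pi_\phi$ by $\zeta_\phi$.
\item $\Pi_\phi$ is nonempty if and only if $\zeta_\phi$ is trivial on $M_Z$. This always holds when $\alg G$ is simply connected.
\item If $\Pi_\phi$ is nonempty and $S_\phi\subset\hat T^\#$, then $|\Pi_\phi|=|J|\cdot|P^\dag(\tilde S_j)|/[M:M_Z]$, for any $j\in J$.
\end{enumerate}
\end{thm}
\begin{proof}
There are finitely many pairs $(j,\tau)$, and up to conjugacy they are all the non-singular pairs with parameter equivalent to $\phi$. So the first sentence follows from Theorems \ref{REP} and \ref{NS}. If two packets meet, the underlying pairs are conjugate by Theorem \ref{REP}, and the parameters are equivalent by Theorem \ref{EMB}. This is (1).

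The image of $\tilde Z^\#$ commutes with $\tilde T$ and with the cover of $G_{sc}$, so it is central in $\tilde G$. It acts on $\rho$ by $\theta_j\psi^{-1}$ and on $\kappa$ by $\psi$. With Theorem \ref{EMB}, this gives (2).

The criterion in (3) follows from Proposition \ref{vary}. Under the identification $\alg M=(Y/Y^\#)\otimes\mu_n$, the subgroup $\alg M_Z$ is defined by the condition $B(y,Y_{sc})\subset n\ints$. It is trivial when $Y=Y_{sc}$.

For (4), Proposition \ref{vary} shows that $|J|/[M:M_Z]$ embeddings contribute. Each contributes $|P^\dag(\tilde S_j)|$ representations $\tau$. This number is independent of $j$, because the extensions $\alg E_a$ are commutative. Suppose that $g\in G$ conjugates $(j\alg S,\tau)$ to $(j'\alg S,\tau')$. Then $j'^{-1}\circ\Int(g)\circ j$ is a rational element of $W$ fixing $\xi$. By Proposition \ref{LIN} it is represented in $S_\phi$, so it is trivial. Thus the pairs are mutually non-conjugate, and each has stabilizer $jS$. By Theorem \ref{REP}, their representations are irreducible and distinct.
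\end{proof}

\subsection{An example}\label{EX}

Let $\alg G$ be split of type $E_8$, with $Q(\alpha^\vee)=1$, $n=2$ and $p>7$. Then $Y^\#=2Y$. Let $\varpi$ be a uniformizer, and let $\alg S$ be a maximal torus on whose lattice the Galois group of $E=F(\sqrt\varpi)$ acts by $-1$. Choose $\tau$ with $\Phi_0$ empty, and let $\phi=\phi(\alg S,\tau)$. Then $S_\phi$ is the $2$-torsion subgroup of $\hat T^\#$. The sets $S_\phi$, $J$ and $M$ all have $256$ elements, and $M_Z$ is trivial. Hence $|\Pi_\phi|=|P^\dag(\tilde S)|$.

The cokernel of $S^\#\to S$ is $Y/2Y$, represented by the elements $y(-1)=N_{E/F}\,y(\sqrt\varpi)$. By \eqref{conjt} and Lemma \ref{transfer}, the commutator of $y(-1)$ and $y'(-1)$ is
$$(\sqrt\varpi,-1)_{E,2}^{B(y,y')}=(-1)^{B(y,y')(q-1)/2}.$$
The form $B$ is nondegenerate modulo $2$. So $\Pi_\phi$ has $256$ members when $q\equiv1\pmod4$, and exactly one member when $q\equiv3\pmod4$.

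\begin{rem}
In the second case the packet cannot be indexed by the irreducible representations of $S_\phi$, although $\alg G$ is split, simply connected and adjoint. The count agrees with that for projective representations of $S_\phi$ with a nondegenerate cocycle. For tori, Le and Zhao \cite{LZ} describe packets by a central extension of the centralizer. We expect a description of that kind for all the packets $\Pi_\phi$, but we have not proved one.
\end{rem}

\end{document}
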